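\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{alemma}{Lemma}
\renewcommand{\thealemma}{\Alph{alemma}}

\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\EL}{\mathcal{E}_{\rm Loyd}}
\newcommand{\EC}{\mathcal{E}_{\rm claw}}
\newcommand{\ER}{\mathcal{E}_{\rm RC}}
\newcommand{\tmix}{\tau_{\rm mix}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\var}{\operatorname{var}}

\begin{document}
\title{The mixing time of the fifteen puzzle on vertex-transitive graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
Let $G$ be a connected vertex-transitive graph with $n$ vertices, degree at least three and spectral gap $\gamma$. We prove that the mixing time of the fifteen puzzle on $G$ lies between $c\gamma^{-1}n\log n$ and $C\gamma^{-1}n\log n$, where $c$ and $C$ are universal positive constants.
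\end{abstract}

\section{Introduction}

In the fifteen puzzle, numbered tiles fill all but one of the cells of a $4\times4$ board, and the player rearranges them by sliding one tile at a time into the vacant cell, or \emph{hole}. Diaconis \cite{D} asked how long it takes to scramble a large puzzle of this kind with random moves. This paper answers the question, up to a universal constant factor, for boards of any shape that look the same from every cell.

Any finite connected graph $G$ can serve as the board, with the tiles sliding along edges. When $G$ is bipartite, each move changes both the sign of the configuration and the side of $G$ that contains the hole, so half of the configurations are out of reach. R.~Wilson \cite{RW} proved that on a $2$-connected graph there is no other obstruction, unless $G$ is a cycle or one special graph with seven vertices.

Following Morris and Raymer \cite{MR}, we give the name \emph{Loyd process} to the Markov chain whose step is determined by a fair coin:
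\begin{enumerate}
\item on heads, the configuration stays as it is;
\item on tails, the hole trades places with the tile on a uniformly chosen neighboring vertex.
\end{enumerate}
On the complete graph with $n$ vertices this is the star transposition shuffle, which mixes in order $n\log n$ steps \cite{FOW,D}. On the $m\times m$ torus, Morris and Raymer placed the mixing time between $cm^4\log m$ and $Cm^4\log^2m$, and they removed the extra logarithm in the journal version of \cite{MR}. Chu and Hough \cite{CH} gave another proof of the upper bound and found the scaling limit of one tile. Recently Hough \cite{H} proved cutoff for tori of fixed dimension and for the square board. The results for tori and boards all rely on the local geometry of the grid, where the hole can go around a tile in a few moves.

We determine the order of the mixing time $\tmix$ on every connected vertex-transitive graph of degree at least three. If the graph has $n$ vertices and its simple random walk has spectral gap $\gamma$, then
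\begin{equation}\label{main}
c\,\frac{n\log n}{\gamma}\;\le\;\tmix\;\le\;C\,\frac{n\log n}{\gamma},
\end{equation}
where $c,C>0$ are universal (Corollary \ref{upper} and Theorem \ref{lower}). In particular the constants do not depend on the degree or the girth. The assumption on the degree is needed, since on a cycle the tiles keep their cyclic order. We also show that the relaxation time has order $n/\gamma$, and that there is always cutoff in the uniform distance (Corollary \ref{window}). We do not find the leading constant in \eqref{main} or prove cutoff in total variation.

For example, the mixing time has order $n\log^2n$ on the hypercube, and order $k^2m^{k+2}\log m$ on $\mathbb{Z}_m^k$, uniformly in $k\ge2$ and $m\ge3$. On every family of vertex-transitive expanders it has order $n\log n$. For bounded degree, this is the order of the number of moves needed merely for most configurations to become reachable. The upper bound in \eqref{main} is the one that Oliveira conjectured for the interchange process, in which any two adjacent particles may be swapped. See Alon \cite{A}, who obtains that bound up to a factor $\log n$ using a method from \cite{HKS}. We use no results about the interchange process.

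For the upper bound we compare the puzzle with shuffling by random $3$-cycles, as was done for grids in \cite{CH,H}. The usual comparison method \cite{DS} writes each $3$-cycle as a sequence of moves and pays the square of its length. That cannot give \eqref{main}, because such a sequence is at least as long as the girth, which can be of order $\log n$ on an expander. We instead measure the effect of a permutation by a distance that ignores everything happening inside a set $A$ of vertices. This distance is equivalent to a Euclidean one, so a journey of the hole inside $A$ can be paid for by a spectral inequality, regardless of its length. The ignored information is then recovered by taking the commutator of two journeys made in disjoint sets. We construct the sets using spectral sparsifiers \cite{BSS}.

For the lower bound we use D.~Wilson's method \cite{DW}, with an eigenfunction of the chain that follows the hole and one tile; compare \cite{MR,H}. The difficulty, pointed out in \cite{MR}, is that a move of the hole changes the contribution of every tile to the statistic. We show that the influence of the hole on a tile is essentially an electrical flow with sources next to the tile, and that this flow is localized enough to save a power of $n$ in the variance.

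\section{Mixing time, spectral gap and solvability}\label{defs}

Throughout, $G$ is a finite, simple, connected, vertex-transitive graph of degree $d\ge3$, with vertex set $V$ of size $n$ and automorphism group $\Gamma$. The letters $c$ and $C$ denote positive universal constants that may change from line to line. Permutations are composed from right to left, and $\Sym(A)$ is the group of permutations of $V$ that fix every vertex outside $A$. We write $A-x$ and $A+x$ for $A\setminus\{x\}$ and $A\cup\{x\}$.

Let $Q$ be the transition matrix of simple random walk on $G$, and let $1-\gamma$ be its second largest eigenvalue, so that $0<\gamma\le2$. Write $\E_{x,y}$ for the average over two independent uniform vertices and $\E_{x\sim y}$ for the average over directed edges. The Poincar\'e inequality says that for all $\phi:V\to\R$,
\begin{equation}\label{poincare}
\E_{x,y}(\phi(x)-\phi(y))^2\le\gamma^{-1}\,\E_{x\sim y}(\phi(x)-\phi(y))^2 .
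\end{equation}

A \emph{configuration} is a bijection $\eta$ from $V$ to $L=\{0,1,\dots,n-1\}$, where the label $0$ stands for the hole. We need the following form of the solvability theorem.

\begin{theorem}[\cite{RW}]\label{wilson}
Let $H$ be a finite simple $2$-connected graph that is neither a cycle nor a certain non-regular graph with seven vertices. Wherever the hole starts, every even permutation of the tiles can be produced by a sequence of moves in $H$ that returns the hole to its starting vertex.
\end{theorem}

A finite connected graph has a vertex that is not a cut vertex, so by transitivity $G$ has no cut vertex and the theorem applies to it. Let $\Omega$ be the set of configurations reachable from the initial one. It consists of half of the configurations if $G$ is bipartite, and of all of them otherwise.

Let $P$ be the transition matrix of the Loyd process on all $n!$ configurations. It is symmetric, with spectrum in $[0,1]$. With $\mathcal U$ the uniform distribution on $\Omega$, define
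\[
\tmix(\epsilon)=\min\{t:\|P^t(\eta,\cdot)-\mathcal U\|_{TV}\le\epsilon\text{ for all }\eta\in\Omega\},\qquad\tmix=\tmix(e^{-1}).
\]
The total variation distance is at most the \emph{uniform distance}
\[
u(t)=\max_{\eta,\eta'\in\Omega}\bigl|\,|\Omega|P^t(\eta,\eta')-1\bigr| .
\]
Automorphisms of $G$ and relabelings of the tiles commute with $P$, and together they act transitively on configurations. So the matrix $(|\Omega|P^t(\eta,\eta')-1)_{\eta,\eta'\in\Omega}$ has constant diagonal. It is also positive semidefinite, and hence
\begin{equation}\label{trace}
u(t)=\sum_{\beta\ne1}\beta^t,
\end{equation}
where $\beta$ runs over the eigenvalues of $P$ on $\Omega$, with multiplicity. The \emph{relaxation time} is the largest value of $1/(1-\beta)$ over these $\beta\neq1$.

\section{Partial distances and comparison techniques}\label{tech}

Let $\cH$ be the Euclidean space of real functions on $L^V$, the set of \emph{all} maps from $V$ to $L$. It is a tensor product of copies of $\R^L$, one for each vertex. A permutation $\sigma$ of $V$ acts on $\cH$ as an isometry by $(\sigma v)(\eta)=v(\eta\circ\sigma)$, and
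\begin{equation}\label{subadd}
\|v-\sigma\sigma'v\|\le\|v-\sigma v\|+\|v-\sigma'v\| .
\end{equation}
Say that $v$ \emph{has its hole at $x$} if $v(\eta)=0$ whenever $\eta(x)\ne0$. Then $\sigma v$ has its hole at $\sigma x$.

Given a real function $F$ on configurations, let $f_x\in\cH$ be equal to $F/\sqrt{(n-1)!}$ on the configurations with $\eta(x)=0$, and to zero elsewhere. For an edge $xy$, and for distinct vertices $x,w_1,w_2,w_3$, define
\[
g(xy)=\|f_y-(x\,y)f_x\|,\qquad T(x;w_1,w_2,w_3)=\|f_x-(w_1\,w_2\,w_3)f_x\| .
\]
The first quantity is symmetric in $x,y$, and the second in $w_1,w_2,w_3$. For a walk or subgraph $S$, we write $g(S)$ for the sum of $g$ over its edges, and similarly for other edge weights. If $\rho$ is the product of the transpositions along a walk $\pi$ from $x$ to $y$, the triangle inequality gives
\begin{equation}\label{path}
\|f_y-\rho f_x\|\le g(\pi).
\end{equation}

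\subsection{Partial distances}

For $A\subset V$ and $v,w\in\cH$, define
\[
\delta_A(v,w)=\min_W\|v-Ww\|,
\]
where $W$ ranges over the orthogonal maps of $\cH$ that act only on the tensor factors in $A$. In the language of quantum information, this is the Bures distance between the reduced states outside $A$; see \cite{U}.

Regard $v$ and $w$ as matrices $M$ and $N$, with rows indexed by $L^{V\setminus A}$ and columns by $L^A$. Then $W$ multiplies $N$ on the right by an orthogonal matrix, so
\begin{equation}\label{formula}
\delta_A(v,w)^2=\|M\|^2+\|N\|^2-2\|M^{\top}N\|_1 .
\end{equation}
Here $\|\cdot\|$ is the Hilbert--Schmidt norm and $\|\cdot\|_1$ is the sum of the singular values.

\begin{lemma}\label{basic}
The function $\delta_A$ is a pseudometric with the following properties.
\begin{enumerate}
\item[(i)] If $A\subset B$, then $\delta_B(v,w)\le\delta_A(v,w)\le\|v-w\|$.
\item[(ii)] If $\sigma\in\Sym(A)$, then $\delta_A(v,\sigma v)=0$.
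\item[(iii)] For every permutation $\sigma$ of $V$, we have $\delta_{\sigma A}(\sigma v,\sigma w)=\delta_A(v,w)$.
\item[(iv)] If $v$ and $w$ both have their hole at $x$, then $\delta_{A-x}(v,w)=\delta_A(v,w)$.
\end{enumerate}
\end{lemma}
\begin{proof}
The maps $W$ form a group of isometries, and everything but (iv) follows from the definition. In (iv), the pair $(M,N)$ for $A$ and the pair for $A-x$ differ only by rows and columns of zeros, and these do not affect \eqref{formula}.
\end{proof}

In particular, if $\pi$ is a path from $y$ to $z$ whose vertices all lie in $A$, then by \eqref{path},
\begin{equation}\label{inside}
\delta_A(f_y,f_z)\le g(\pi).
\end{equation}

\subsection{Comparison techniques}

The first lemma carries inequalities for a single particle over to $\delta_A$.

\begin{lemma}\label{transfer}
Let $I$ be a finite set, and let $\alpha_{ij},\beta_{ij}\ge0$ be such that $\sum\alpha_{ij}(\phi_i-\phi_j)^2\le\sum\beta_{ij}(\phi_i-\phi_j)^2$ for all $\phi\in\R^I$. Then for every $A\subset V$ and all vectors $v_i\in\cH$,
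\[
\sum\alpha_{ij}\,\delta_A(v_i,v_j)^2\le2\sum\beta_{ij}\,\delta_A(v_i,v_j)^2 .
\]
\end{lemma}
\begin{proof}
Write $|M|=(MM^{\top})^{1/2}$. We claim that, in the notation of \eqref{formula},
\begin{equation}\label{embed}
\delta_A(v,w)^2\le\bigl\||M|-|N|\bigr\|^2\le2\,\delta_A(v,w)^2 .
\end{equation}
The lemma follows by applying the hypothesis to each entry of the matrices $|M_i|$.

The polar decomposition gives $\tr(|M||N|)\le\||M||N|\|_1=\|M^\top N\|_1$, which proves the first inequality. Since $|N|$ is unchanged when $N$ is multiplied on the right by an orthogonal matrix, the second reduces to the inequality $\||M|-|N|\|^2\le2\|M-N\|^2$ of Araki and Yamagami \cite{AY}. We recall its proof. Let $X$ and $Y$ be symmetric matrices with eigenvalues $\xi_i$ and $\zeta_j$ and orthonormal eigenvectors $x_i$ and $y_j$. Then
\[
\bigl\||X|-|Y|\bigr\|^2=\sum_{i,j}(|\xi_i|-|\zeta_j|)^2\langle x_i,y_j\rangle^2\le\sum_{i,j}(\xi_i-\zeta_j)^2\langle x_i,y_j\rangle^2=\|X-Y\|^2 .
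\]
Take $X=\left(\begin{smallmatrix}0&M\\M^\top&0\end{smallmatrix}\right)$ and $Y=\left(\begin{smallmatrix}0&N\\N^\top&0\end{smallmatrix}\right)$, and note that $|M|-|N|$ is a block of $|X|-|Y|$.
\end{proof}

The second lemma turns two partial distances into a true one. It is a version of the classical fact that two permutations whose supports share exactly one point have a $3$-cycle as their commutator.

\begin{lemma}\label{comm}
Let $A$ and $A'$ be disjoint, and let $y\in A$, $z\in A'$ and $s\notin A\cup A'$. Then for all $v\in\cH$,
\[
\|v-(s\,y\,z)v\|\le2\,\delta_A(v,(s\,y)v)+2\,\delta_{A'}(v,(s\,z)v).
\]
\end{lemma}
\begin{proof}
Call the two distances $\delta$ and $\delta'$. Choose $W$ acting on $A$ and $W'$ acting on $A'$ such that $\|(s\,y)v-Wv\|=\delta$ and $\|(s\,z)v-W'v\|=\delta'$. Since $W$ commutes with $(s\,z)$,
\[
\|(s\,z)(s\,y)v-WW'v\|\le\delta+\|W(s\,z)v-WW'v\|=\delta+\delta'.
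\]
In the same way $\|(s\,y)(s\,z)v-W'Wv\|\le\delta+\delta'$. But $WW'=W'W$, so $\tau=(s\,y\,z)$ satisfies $\|\tau v-\tau^{-1}v\|\le2\delta+2\delta'$. The left side equals $\|v-\tau v\|$ because $\tau$ has order three.
\end{proof}

\section{Mixing time upper bound: main theorem}

A \emph{claw} $(x;a,b,b')$ consists of a vertex $x$, its center, and three distinct neighbors of $x$, its leaves. We compare three chains, each of which holds with probability $\frac12$ and otherwise moves as follows.
\begin{enumerate}
\item Loyd chain: swap the hole with a random neighboring tile.
\item Claw chain: apply a $3$-cycle to three random tiles adjacent to the hole.
\item Random $3$-cycles (RC): apply a $3$-cycle to three random tiles.
\end{enumerate}
For a function $F$ on configurations, define
\[
\EL=\E_{x\sim y}\,g(xy)^2,\qquad\EC=\E\,T(x;a,b,b')^2,\qquad\ER=\E\,T(x;w_1,w_2,w_3)^2 .
\]
The second average is over claws, and the third is over all quadruples of distinct vertices. Each quantity is the mean square change of $F$ in one move from a uniform configuration, which is four times the Dirichlet form of the corresponding chain.

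\begin{theorem}\label{comparison}
For every function $F$ on configurations,
\[
\ER\le\frac C\gamma\,\EL .
\]
\end{theorem}
\begin{proof}
This is the combination of the two inequalities
\[
\ER\le\frac C\gamma\,(\EL+\EC);\qquad\EC\le C\,\EL .
\]
The first is Lemma \ref{global}, proved in Section \ref{secglobal}. The second is Lemma \ref{local}, proved in Section \ref{seclocal}.
\end{proof}

\begin{corollary}\label{upper}
The relaxation time of the Loyd process is at most $Cn/\gamma$, and $u(t)\le1/n$ for $t\ge C\gamma^{-1}n\log n$. In particular $\tmix\le C\gamma^{-1}n\log n$.
\end{corollary}
\begin{proof}
Let $m=n-1$. The group $S_m$ acts on functions of the configuration by relabeling the tiles. This action commutes with $P$ and consists of $n$ copies of the regular representation. For a partition $\nu$ of $m$, let $d_\nu$ be the dimension of the corresponding irreducible representation, and let $r_\nu$ be its character at a $3$-cycle divided by $d_\nu$. Let $k(\nu)=m-\max(\nu_1,\nu_1')$, where $\nu_1$ and $\nu'_1$ are the lengths of the first row and column.

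The $\nu$-isotypic subspace has dimension $nd_\nu^2$, and on it $\ER=2(1-r_\nu)\E F^2$. By Theorem \ref{comparison} and Lemma \ref{chars} in Appendix A, the eigenvalues of $P$ on this subspace are at most $e^{-c\gamma k(\nu)/n}$.

There are two partitions with $k(\nu)=0$. Their subspaces consist of the functions $\phi(\eta^{-1}(0))$ and $\sgn(\eta)\phi(\eta^{-1}(0))$, on which $P$ acts as $(I+Q)/2$ and $(I-Q)/2$. By the definition of $\gamma$ and Lemma \ref{bottom} in Appendix B, the eigenvalues other than $1$ of these matrices are at most $1-\gamma/(2n)$. This proves the bound on the relaxation time. By \eqref{trace} and the dimension bound in Lemma \ref{chars},
\[
u(t)\le2n\,e^{-c\gamma t/n}+2n\sum_{k\ge1}\bigl(n^2e^{-c\gamma t/n}\bigr)^k,
\]
which is at most $1/n$ when $t\ge C\gamma^{-1}n\log n$.
\end{proof}

\section{Comparison of Loyd and claw chains with random 3-cycles}\label{secglobal}

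Throughout this section we fix $F$ and write $D=\EL+\EC$.

\begin{lemma}\label{global}
We have $\ER\le CD/\gamma$.
\end{lemma}

We will use the standard fact that a family of $3$-cycles whose supports form a connected hypergraph generates the alternating group on the union of the supports.

\subsection{Local rearrangements}

For each vertex $u$, choose the pair of neighbors $p,q$ for which the mean of $T(u;p,q,w)^2$ over the remaining neighbors $w$ is smallest. For those $w$ put $\kappa_{uw}=(p\,q\,w)$. Let $\kappa_{up}=\kappa_{uq}$ be the one among these $3$-cycles that moves $f_u$ the least. Thus $\kappa_{uw}$ always moves $w$, and the mean of $\|f_u-\kappa_{uw}f_u\|^2$ over directed edges is at most $\EC$. Define
\[
\omega(uw)=g(uw)+\|f_u-\kappa_{uw}f_u\|+\|f_w-\kappa_{wu}f_w\|,
\]
so that $\E_{u\sim w}\,\omega(uw)^2\le6D$.

\begin{lemma}\label{rearrange}
Let $S$ be a subtree of $G$ with at most $62$ vertices, and let $x,y\in S$. Suppose that $\sigma\in\Sym(S)$ sends $x$ to $y$, and that the parity of $\sigma$ is that of the distance from $x$ to $y$ in $S$. Then $\|f_y-\sigma f_x\|\le C\omega(S)$.
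\end{lemma}
\begin{proof}
For $u\in S$, let $\rho_u$ be the product of the transpositions along the path in $S$ from $x$ to $u$. For each directed edge $uw$ of $S$, put $\tau_{uw}=\rho_u^{-1}\kappa_{uw}\rho_u$. By \eqref{path}, $\|f_x-\tau_{uw}f_x\|\le3\omega(S)$.

The $3$-cycles $\tau_{uw}$ with the same $u$ have overlapping supports. If $w$ is the endpoint of $uw$ farther from $x$, then $\rho_w^{-1}u=\rho_u^{-1}w=w$, so both $\tau_{uw}$ and $\tau_{wu}$ move $w$. Hence these $3$-cycles generate the alternating group on a set of bounded size that contains $S-x$. The permutation $\rho_y^{-1}\sigma$ is even and belongs to $\Sym(S-x)$, so it is a product of boundedly many of them. By \eqref{subadd} and \eqref{path},
\[
\|f_y-\sigma f_x\|\le\|f_y-\rho_yf_x\|+\|f_x-\rho_y^{-1}\sigma f_x\|\le C\omega(S).\qedhere
\]
\end{proof}

\begin{lemma}\label{cells}
If $n\ge6$, then $V$ can be partitioned into subtrees $S_i$, each with between $6$ and $31$ vertices, such that $\sum_i\omega(S_i)^2\le CnD$.
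\end{lemma}
\begin{proof}
If $d\le5$, let $H=G$. Otherwise, partition the edges into $d+1$ matchings by Vizing's theorem, and let $H$ be the union of the six matchings with the smallest sums of $\omega^2$. Each vertex misses exactly one matching, so it has degree $5$ or $6$ in $H$. In both cases $H$ has maximum degree at most $6$, its components have at least $6$ vertices, and $\sum_{e\in H}\omega(e)^2\le CnD$.

Take a spanning tree of each component, and delete edges for as long as this leaves every tree with at least $6$ vertices. In a remaining tree, the smaller side of each edge has at most $5$ vertices. So the branches at a centroid have at most $5$ vertices each, and the tree has at most $1+6\cdot5$. The Cauchy--Schwarz inequality finishes the proof.
\end{proof}

\subsection{Proof of Lemma \ref{global}}

There are finitely many graphs with $n<40$, and for them the lemma follows from Theorem \ref{wilson} and \eqref{path}. So assume that $n\ge40$. We call the trees $S_i$ of Lemma \ref{cells} \emph{cells}, and write $S(x)$ for the cell containing $x$. For an edge $xy$ between different cells, let $S_{xy}$ be the tree formed by that edge and the two cells. For an edge inside a cell, let $S_{xy}$ be empty. Then
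\begin{equation}\label{cellcost}
\E_x\,\omega(S(x))^2+\E_{x\sim y}\,\omega(S_{xy})^2\le CD .
\end{equation}

In each cell $S_i$, mark six distinct vertices $h_i,s_i,r_i,h'_i,s'_i,r'_i$. We will put the hole at $h_i$ and watch the tile at $s_i$, while $r_i$ serves to correct parity. Let $A_0$ be the set of all $h_i$ and $r_i$, let $A$ be the set of all $h_i$, $s_i$ and $r_i$, and let $A'$ be the set of primed vertices. In the expectations below, $i,j,k$ are the indices of the cells containing three independent uniform vertices.

\medskip\noindent{\bf Step 1: moving the hole alone.}
Suppose that the edge $xy$ joins different cells $S_i$ and $S_j$. One of the permutations $(h_i\,h_j)$ and $(h_i\,h_j)(r_i\,r_j)$ has the parity required by Lemma \ref{rearrange}. Both lie in $\Sym(A_0)$, so $\delta_{A_0}(f_{h_i},f_{h_j})\le C\omega(S_{xy})$. Assign the vector $f_{h_i}$ to every vertex of $S_i$, and apply Lemma \ref{transfer} to the inequality \eqref{poincare}. By \eqref{cellcost},
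\begin{equation}\label{step1}
\E\,\delta_{A_0}(f_{h_i},f_{h_j})^2\le CD/\gamma .
\end{equation}

\noindent{\bf Step 2: moving the hole together with a tile.}
Fix a cell $S_o$ and put $v_i=(s_o\,s_i)f_{h_i}$, where $(s\,s)$ means the identity. Any two elements of $\Sym(A)$ that send $s_j$ to $s_i$ differ by left multiplication by an element of $\Sym(A-s_i)$. Hence Lemma \ref{basic}(ii) and (iii) give
\[
\delta_{A-s_o}(v_i,v_j)=\delta_{A-s_i}(f_{h_i},\sigma f_{h_j})\qquad\text{for every $\sigma\in\Sym(A)$ with $\sigma s_j=s_i$.}
\]
If $xy$ joins different cells $S_i$ and $S_j$, take $\sigma=(h_i\,h_j)(s_i\,s_j)$, multiplied by $(r_i\,r_j)$ if the parity requires it. Lemma \ref{rearrange} then bounds this distance by $C\omega(S_{xy})$. For general $i$ and $j$, take $\sigma=(s_i\,s_j)$. Arguing as in Step 1, with the vectors $v_i$ and the set $A-s_o$, we obtain
\[
\E\,\delta_{A-s_i}(f_{h_i},(s_i\,s_j)f_{h_j})^2\le CD/\gamma .
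\]
By Lemma \ref{basic}(i) and (iii), $\delta_{A-s_i}((s_i\,s_j)f_{h_j},(s_i\,s_j)f_{h_i})\le\delta_{A_0}(f_{h_j},f_{h_i})$. So \eqref{step1} and the triangle inequality yield
\begin{equation}\label{step2}
\E\,\delta_{A-s_i}(f_{h_i},(s_i\,s_j)f_{h_i})^2\le CD/\gamma .
\end{equation}

\noindent{\bf Step 3: the commutator.}
The bound \eqref{step2} also holds for the primed vertices. Choose $\sigma\in\Sym(S_i)$ that sends $h'_i$ to $h_i$ and $s'_i$ to $s_i$, fixes $r'_i$, and has the parity required by Lemma \ref{rearrange}. Put $B_i=A'\setminus\{h'_i,s'_i\}$, so that $\sigma(A'-s'_i)=B_i+h_i$. For $k\ne i$, Lemma \ref{basic}(iii) and (iv) give
\[
\delta_{A'-s'_i}(f_{h'_i},(s'_i\,s'_k)f_{h'_i})=\delta_{B_i}(\sigma f_{h'_i},(s_i\,s'_k)\sigma f_{h'_i}).
\]
Replacing $\sigma f_{h'_i}$ by $f_{h_i}$ changes the right side by at most $C\omega(S_i)$. We can now apply Lemma \ref{comm} to $f_{h_i}$ and the disjoint sets $A-s_i$ and $B_i$. The result is
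\[
\E\bigl[\one\{j\ne i,\,k\ne i\}\,T(h_i;s_i,s_j,s'_k)^2\bigr]\le CD/\gamma .
\]
Average this over all choices of the marked vertices. Since the cells have bounded size,
\begin{equation}\label{step3}
\sum_x\ \sum_{u\in S(x)-x}\ \sum_{\substack{y,z\notin S(x)\\y\ne z}}T(x;u,y,z)^2\le Cn^3D/\gamma .
\end{equation}

\noindent{\bf Step 4: arbitrary 3-cycles.}
If $w,y,z$ are distinct vertices outside $S(x)$, and $u\in S(x)-x$, then $(w\,y\,z)=(u\,w\,y)(u\,y\,z)$. So \eqref{step3} and \eqref{subadd} imply
\[
\sum_x\ \sum_{w\ne x}\ \sum_{\substack{y,z\notin S(x)+w\\y\ne z}}T(x;w,y,z)^2\le Cn^4D/\gamma .
\]
Finally, let $x,w_1,w_2,w_3$ be distinct. As $n\ge40$, there are at least $cn^2$ pairs of distinct vertices $y,z$ outside $S(x)\cup\{w_1,w_2,w_3\}$. For each pair, the three cycles $(w_l\,y\,z)$ generate the alternating group on five points, so $T(x;w_1,w_2,w_3)^2\le C\sum_lT(x;w_l,y,z)^2$. Averaging over the pairs, and then over $x,w_1,w_2,w_3$, proves the lemma. \qed

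\section{Comparison of Loyd chain with claw chain}\label{seclocal}

\begin{lemma}\label{local}
For every function $F$ on configurations, $\EC\le C\,\EL$.
\end{lemma}

We treat one orbit of claws at a time. For an edge $e$ and a claw $\kappa$, let $\bar g(e)^2$ and $\bar T(\kappa)^2$ be the means of $g(\varphi e)^2$ and $T(\varphi\kappa)^2$ over $\varphi\in\Gamma$. Replacing $F$ by the function $\eta\mapsto F(\eta\circ\varphi^{-1})$ replaces $g(e)$ and $T(\kappa)$ by $g(\varphi e)$ and $T(\varphi\kappa)$. This gives the following \emph{averaging principle}: if a linear inequality among the quantities $g(e)^2$ and $T(\kappa)^2$ holds for every $F$, then it also holds for the quantities $\bar g(e)^2$ and $\bar T(\kappa)^2$.

\subsection{Frames}

An \emph{$\ell$-frame} for the claw $(x;a,b,b')$ is a finite tree, contained in the graph, with the following properties.
\begin{enumerate}
\item It contains the three edges of the claw, and two further edges $ap$ and $ap'$.
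\item Every path in it has at most $\ell$ vertices.
\item When $x$ and $a$ are deleted, each of the four components containing $b$, $b'$, $p$ and $p'$ has at least $10^6\ell^3$ vertices. We call these components the \emph{branches}.
\end{enumerate}

\begin{lemma}\label{frames}
There is a universal constant $\ell_0$ such that every claw $(x;a,b,b')$ in a finite vertex-transitive graph $H$, connected or not, has one of the following properties.
\begin{enumerate}
\item[(a)] With the hole at $x$, the $3$-cycle $(a\,b\,b')$ can be produced by at most $\ell_0$ moves in $H$.
\item[(b)] After a reordering of its leaves, the claw has an $\ell$-frame in $H$ for some $\ell\le\ell_0$.
\end{enumerate}
\end{lemma}
\begin{proof}
If the degree is at least $10^9$, we obtain a $6$-frame by choosing $p$ and $p'$, and then greedily attaching new neighbors to each of $b,b',p,p'$. So if the lemma is false, there are counterexamples $H_j$ of bounded degree for $\ell_0=j\to\infty$. Pass to a subsequence along which, for every radius, the balls around $x$ with the claw marked are eventually isomorphic. The limit $H_\infty$ is a connected, locally finite graph, possibly finite, of degree at least three. All its rooted balls of a given radius are isomorphic, so it is vertex-transitive by K\"onig's lemma. A finite sequence of moves or a frame in $H_\infty$ would also be present in $H_j$ for large $j$, so finding either one gives a contradiction.

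\medskip\noindent{\bf Case 1: $H_\infty$ has no cut vertex.}
Any two edges then lie on a common cycle. Taking a union of cycles through $xa$, we find a finite $2$-connected subgraph that contains the claw, and that either has at least eight vertices or is all of $H_\infty$. Theorem \ref{wilson} applies to it.

\medskip\noindent{\bf Case 2: every vertex of $H_\infty$ is a cut vertex.}
If each leaf of the claw is adjacent to another leaf, then the four vertices of the claw induce a $2$-connected graph that is not a cycle, and Theorem \ref{wilson} applies again. Otherwise we may assume that $a$ is adjacent to neither $b$ nor $b'$. Then $a$ has two neighbors $p,p'$ outside the claw, and we have a tree with leaves $b,b',p,p'$.

Let $w$ be a leaf of any finite tree $S$ in $H_\infty$. Since $S-w$ is connected, some component of $H_\infty-w$ is disjoint from $S$. This component contains a neighbor $u$ of $w$, and two neighbors of $u$. Adding these three vertices to $S$ replaces $w$ by two new leaves. Do this to every leaf in turn, for $k$ rounds. Each branch then has at least $2^k$ vertices, and each path has at most $4k+4$. For large $k$ this is a $(4k+4)$-frame.
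\end{proof}

\subsection{Closing up paths in a sparse set}

A frame provides two paths that meet only in the edge $xa$. The next lemma describes what is gained by joining the ends of one of them.

\begin{lemma}\label{ear}
Let $\pi$ be a path from $y$ to $z$ that passes through $b,x,a,p$ consecutively. Let $B\subset V$ contain all the vertices of $\pi$ other than $x$ and $a$, and neither of these two. Then
\[
\delta_B(f_x,(a\,b)f_x)\le\delta_B(f_y,f_z)+g(\pi).
\]
\end{lemma}
\begin{proof}
Let $\rho=(a\,p)(x\,a)$. Apply \eqref{inside} to the parts of $\pi$ before $b$ and after $p$, and \eqref{path} to the three middle edges. This gives
\[
\delta_B(\rho f_x,(x\,b)f_x)\le\delta_B(f_y,f_z)+g(\pi).
\]
The permutation $\sigma=(b\,p)(a\,b)$ fixes $x$ and satisfies $\rho\sigma=(b\,p)(x\,b)$. Also $\rho(B-p+x)=B$. By Lemma \ref{basic},
\begin{align*}
\delta_B(f_x,(a\,b)f_x)&=\delta_B(f_x,\sigma f_x)\le\delta_{B-p}(f_x,\sigma f_x)=\delta_{B-p+x}(f_x,\sigma f_x)\\
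&=\delta_B(\rho f_x,\rho\sigma f_x)=\delta_B(\rho f_x,(x\,b)f_x).\qedhere
\end{align*}
\end{proof}

To join the ends of many paths inside one small set, we use the following theorem.

\begin{theorem}[\cite{BSS}]\label{bss}
Let $(y_i,z_i)_{i\in I}$ be the edges of a finite loopless multigraph with vertex set $X$. There are weights $m_i\ge0$, at most $4|X|$ of them nonzero, such that for all $\phi:X\to\R$,
\[
\sum_i(\phi(y_i)-\phi(z_i))^2\le\sum_im_i(\phi(y_i)-\phi(z_i))^2\le9\sum_i(\phi(y_i)-\phi(z_i))^2 .
\]
\end{theorem}

Taking traces in the second inequality shows that $\sum_im_i\le9|I|$.

\begin{lemma}\label{sparse}
Let $Y$ and $Z$ be two branches of an $\ell$-frame $S$ in $G$, and let $U\subset V$ satisfy $|U|\le n/(100\ell)$. Then there exist
\begin{enumerate}
\item a set $\Gamma_0\subset\Gamma$ with $|\Gamma_0|\ge0.9|\Gamma|$;
\item for each $\varphi\in\Gamma_0$, a path $\pi_\varphi$ in $\varphi S$ that avoids $U$ and runs from some $y_\varphi\in\varphi Y$ to some $z_\varphi\in\varphi Z$;
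\item a set $A\subset V\setminus U$ with $|A|\le n/(10^4\ell^2)$, and weights $m_\varphi\ge0$ with sum at most $9|\Gamma|$,
\end{enumerate}
such that for every $F$,
\[
\sum_{\varphi\in\Gamma_0}\delta_A(f_{y_\varphi},f_{z_\varphi})^2\le2\sum_{\varphi\in\Gamma_0}m_\varphi\,g(\pi_\varphi)^2 .
\]
\end{lemma}
\begin{proof}
Let $N=10^6\ell^3$. Assign independent uniform values in $[0,1]$ to the vertices of $G$, and let $X$ be the set of vertices with value at most $10/N$. Let $y_\varphi$ and $z_\varphi$ be the vertices of least value in $\varphi Y$ and $\varphi Z$, and let $\pi_\varphi$ be the path between them in $\varphi S$. Let $\Gamma_0$ be the set of $\varphi$ for which $\pi_\varphi$ avoids $U$ and has both ends in $X$.

Choose $\varphi$ uniformly from $\Gamma$, so that the image of any fixed vertex is uniform on $V$. The path $\varphi^{-1}\pi_\varphi$ is independent of $\varphi$, because given $\varphi$ its ends are uniform on $Y\times Z$. Hence $\pi_\varphi$ meets $U$ with probability at most $\ell|U|/n\le0.01$. Each end lies outside $X$ with probability at most $e^{-10}$. So the expected proportion of $\Gamma$ outside $\Gamma_0$ is less than $0.02$. By Markov's inequality, there is an assignment of values for which $|\Gamma_0|\ge0.9|\Gamma|$ and $|X|\le20n/N$. Fix one.

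Apply Theorem \ref{bss} to the edges $(y_\varphi,z_\varphi)$, $\varphi\in\Gamma_0$, and let $A$ be the union of the paths $\pi_\varphi$ with $m_\varphi>0$. Then $A$ avoids $U$ and $|A|\le80\ell n/N\le n/(10^4\ell^2)$. The stated inequality follows from Lemma \ref{transfer} and \eqref{inside}.
\end{proof}

\subsection{Proof of Lemma \ref{local}}

Fix a claw $\kappa=(x;a,b,b')$, and let $\varepsilon=\max(\bar g(xa),\bar g(xb),\bar g(xb'))$. It is enough to prove that
\begin{equation}\label{orbit}
\bar T(\kappa)^2\le C\varepsilon^2,
\end{equation}
since the lemma then follows by averaging over claws. Let $H$ be the subgraph of $G$ formed by the $\Gamma$-orbits of the three edges of $\kappa$. It is vertex-transitive, and $\bar g\le\varepsilon$ on all its edges. We apply Lemma \ref{frames} to $H$.

In case (a), \eqref{path} bounds $T(\kappa)^2$ by $\ell_0$ times a sum of at most $\ell_0$ terms $g(e)^2$ with $e\in H$. The averaging principle gives \eqref{orbit}.

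In case (b), apply Lemma \ref{sparse} to the branches containing $b$ and $p$, with $U=\emptyset$, to obtain $\Gamma_0,\pi_\varphi,A,m_\varphi$. Call a vertex \emph{heavy} if it lies on more than $200\ell^2|\Gamma|/n$ of the paths $\pi_\varphi$. There are at most $n/(200\ell)$ heavy vertices. So we may apply Lemma \ref{sparse} a second time, to the branches containing $b'$ and $p'$, with $U$ consisting of $A$ and the heavy vertices. Denote the resulting objects by $\Gamma'_0,\pi'_\varphi,A',m'_\varphi$.

Since $A'$ has no heavy vertex, it meets at most $|A'|\cdot200\ell^2|\Gamma|/n\le0.02|\Gamma|$ of the paths $\pi_\varphi$. Let $\Gamma_1$ be the set of $\varphi\in\Gamma_0\cap\Gamma'_0$ for which $\pi_\varphi$ avoids $A'$. Then $|\Gamma_1|\ge|\Gamma|/2$. For $\varphi\in\Gamma_1$, define
\[
B=A\cup(\pi_\varphi\setminus\{\varphi x,\varphi a\}),\qquad B'=A'\cup(\pi'_\varphi\setminus\{\varphi x,\varphi a\}).
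\]
The two paths meet exactly in $\varphi x$ and $\varphi a$. The set $A$ is disjoint from $A'$ and from $\pi'_\varphi$, and $A'$ is disjoint from $\pi_\varphi$. Hence $B$ and $B'$ are disjoint, and neither contains $\varphi x$ or $\varphi a$. Lemma \ref{comm} with $s=\varphi a$, followed by Lemma \ref{ear} and Lemma \ref{basic}(i), gives
\[
T(\varphi\kappa)\le2\bigl[\delta_A(f_{y_\varphi},f_{z_\varphi})+g(\pi_\varphi)+\delta_{A'}(f_{y'_\varphi},f_{z'_\varphi})+g(\pi'_\varphi)\bigr].
\]
Square this, sum over $\Gamma_1$, and use Lemma \ref{sparse} and the Cauchy--Schwarz inequality:
\[
\sum_{\varphi\in\Gamma_1}T(\varphi\kappa)^2\le16\ell\sum_{\varphi\in\Gamma_0}(1+2m_\varphi)\sum_{e\in\pi_\varphi}g(e)^2+16\ell\sum_{\varphi\in\Gamma'_0}(1+2m'_\varphi)\sum_{e\in\pi'_\varphi}g(e)^2 .
\]
None of the sets, paths or weights depends on $F$, so the averaging principle applies. After averaging, the left side becomes $|\Gamma_1|\bar T(\kappa)^2$. All the edges on the right belong to $H$, so that side becomes at most $C\ell^2|\Gamma|\varepsilon^2$. Since $\ell\le\ell_0$, this proves \eqref{orbit}. \qed

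\section{Lower bound}

Under one move, the positions $(h,x)$ of the hole and of a given tile change to $(h',(h\,h')x)$, where $h'$ is a uniform neighbor of $h$. Let $K$ be the transition matrix of this chain on pairs of distinct vertices. It is symmetric, and it is irreducible by Theorem \ref{wilson}. Let $1-\lambda$ be its second largest eigenvalue. In equilibrium the tile moves with probability $1/(n-1)$, along a uniform edge. Testing with functions of $x$ alone therefore gives
\begin{equation}\label{lambda}
0<\lambda\le\frac{\gamma}{n-1}.
\end{equation}

Take an orthonormal basis of the $(1-\lambda)$-eigenspace of $K$ as the coordinates of a vector-valued function $\psi(h,x)$, and scale it so that the mean of $|\psi|^2$ is $1$. For each $\varphi\in\Gamma$ there is an orthogonal matrix $O_\varphi$ such that $\psi(\varphi h,\varphi x)=O_\varphi\psi(h,x)$. By transitivity, a scalar quantity that is built invariantly from $\psi$ and one vertex does not depend on that vertex, and so equals its average. We use this repeatedly. For instance, the vector
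\[
\bar\psi(x)=\frac1{n-1}\sum_{h\ne x}\psi(h,x)
\]
has the same length for every $x$, and this length is at most $1$.

Let $(\eta_t)$ be the Loyd process started from $\eta_0$. Our distinguishing statistic is
\[
\Phi(\eta)=\sum_{i=1}^{n-1}\bigl\langle\bar\psi(\eta_0^{-1}(i)),\ \psi(\eta^{-1}(0),\eta^{-1}(i))\bigr\rangle .
\]
It satisfies $P\Phi=(1-\lambda/2)\Phi$. The next two lemmas say that it starts out large and has small increments.

\begin{alemma}\label{lemmaa}
We have $\Phi(\eta_0)\ge n-C$.
\end{alemma}

\begin{alemma}\label{lemmab}
For every configuration $\eta$, we have $\sum_{\eta'}P(\eta,\eta')(\Phi(\eta')-\Phi(\eta))^2\le Cn^{9/5}\lambda$.
\end{alemma}

\begin{theorem}\label{lower}
If $t\le\frac1{20}\gamma^{-1}(n-1)\log n$, then $\|P^t(\eta_0,\cdot)-\mathcal U\|_{TV}\ge1-Cn^{-1/10}$. In particular $\tmix\ge c\gamma^{-1}n\log n$.
\end{theorem}
\begin{proof}
There are finitely many graphs of each size, so we may assume that $n$ is large. By Lemma \ref{lemmab},
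\[
\var\Phi(\eta_{t+1})\le(1-\lambda/2)^2\var\Phi(\eta_t)+Cn^{9/5}\lambda .
\]
Hence the variance is at most $Cn^{9/5}$ at all times, and also under $\mathcal U$. The mean under $\mathcal U$ is zero. For $t$ in the stated range, Lemma \ref{lemmaa} and \eqref{lambda} give $\E\,\Phi(\eta_t)\ge\frac n2e^{-\lambda t}\ge\frac12n^{19/20}$. Now apply Chebyshev's inequality, under both distributions, to the event $\{\Phi\ge\frac14n^{19/20}\}$.
\end{proof}

\begin{corollary}\label{window}
The relaxation time lies between $cn/\gamma$ and $Cn/\gamma$. Along any sequence of graphs $G$ with $n\to\infty$, the uniform distance has cutoff at a time of order $\gamma^{-1}n\log n$, with a window of order at most $n/\gamma$.
\end{corollary}
\begin{proof}
The first statement follows from Corollary \ref{upper} and \eqref{lambda}, since $1-\lambda/2$ is an eigenvalue of $P$ on $\Omega$. The second follows by a standard argument \cite{CS}. By Corollary \ref{upper} and Theorem \ref{lower}, the first time at which $u(t)\le e^{-1}$ has order $\gamma^{-1}n\log n$. By \eqref{trace}, $u(t+s)\le e^{-c\gamma s/n}u(t)$ for all $s,t\ge0$.
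\end{proof}

\subsection{Proof of Lemma \ref{lemmaa}}

The eigenvalue equation gives
\begin{equation}\label{energy}
\E_{h\sim h'}\sum_{x\ne h}|\psi(h',(h\,h')x)-\psi(h,x)|^2=2(n-1)\lambda .
\end{equation}
The term $x=h'$ shows that $\E_{x\sim a}|\psi(a,x)-\psi(x,a)|^2\le2n\lambda$. Next, apply Lemma \ref{local} to each coordinate of $F(\eta)=\psi(\eta^{-1}(0),\eta^{-1}(1))$, and add the results. We obtain
\[
\frac3{n-1}\,\E|\psi(x,a)-\psi(x,b)|^2\le C\lambda,
\]
where $a$ and $b$ are distinct uniform neighbors of a uniform vertex $x$. Extend $\psi$ to the diagonal by $\psi(x,x)=\frac1d\sum_{a\sim x}\psi(a,x)$. The last two bounds and the triangle inequality yield
\begin{equation}\label{near}
\E_{x\sim a}\bigl[|\psi(x,a)-\psi(x,x)|^2+|\psi(a,x)-\psi(x,x)|^2\bigr]\le Cn\lambda .
\end{equation}

Write $\psi_x=\psi(\cdot,x)$. For a vector-valued function $v$ on $V$, let
\[
\cQ(v)=n\,\E_{h\sim h'}|v(h)-v(h')|^2=2\langle v,(I-Q)v\rangle,
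\]
where the inner product uses counting measure. The quantity $\cQ(\psi_x)$ equals its average over $x$, so \eqref{energy} and \eqref{near} give $\cQ(\psi_x)\le Cn\lambda$. By \eqref{poincare} and \eqref{lambda},
\[
(n-1)(1-|\bar\psi(x)|^2)=\min_{\xi}\sum_{h\ne x}|\psi_x(h)-\xi|^2\le\frac{\cQ(\psi_x)}{2\gamma}\le C .
\]
Finally, if $h$ is the initial position of the hole, then $\Phi(\eta_0)=\sum_{x\ne h}\langle\bar\psi(x),\psi(h,x)\rangle$. This equals its average over $h$, which is $(n-1)|\bar\psi|^2\ge n-C$. \qed

\subsection{Proof of Lemma \ref{lemmab}}

When the hole moves from $h$ to $h'$, the statistic changes by at most
\[
|\psi(h',h)-\psi(h,h')|+\sum_x|\psi_x(h')-\psi_x(h)| .
\]
The mean square of this expression over $h'$ does not depend on $h$, so we may average over $h$ as well. By \eqref{energy}, the first term has mean square at most $2n\lambda$. It remains to show that
\begin{equation}\label{goal}
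\E_{h\sim h'}\Bigl(\sum_x|\psi_x(h')-\psi_x(h)|\Bigr)^2\le Cn^{9/5}\lambda .
\end{equation}
The Cauchy--Schwarz inequality alone gives only $Cn^2\lambda$. We gain by splitting $\psi_x$ into a part with small $\ell^1$ norm and a part with small energy. This is a simple form of the localization of electrical flows; compare \cite{SRS}.

Define $\rho_x(a)=\frac1d(\psi(x,a)-\psi(x,x))$ for $a\sim x$, and $\rho_x=0$ elsewhere. For $h\ne x$ we have $K\psi(h,x)=Q\psi_x(h)+\rho_x(h)$, while $Q\psi_x(x)=\psi_x(x)$. Therefore
\begin{equation}\label{poisson}
(I-Q)\psi_x=\lambda\psi_x\one_{V-x}+\rho_x .
\end{equation}
Summing over $V$ shows that $q_x:=\sum_a\rho_x(a)$ equals $-\lambda(n-1)\bar\psi(x)$. By \eqref{lambda} and \eqref{near},
\begin{equation}\label{charge}
|q_x|^2\le n\lambda\gamma,\qquad d\sum_a|\rho_x(a)|^2\le Cn\lambda .
\end{equation}
Let $\tilde Q=(I+Q)/2$ and $s=\lceil n^{2/5}\rceil$, and write
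\[
\psi_x=\alpha_x+\beta_x,\qquad\text{where }\ \alpha_x=\frac12\sum_{t=0}^{s-1}\tilde Q^t\rho_x .
\]

\noindent{\bf The part $\alpha_x$.}
By \eqref{charge}, $\sum_h|\alpha_x(h)|\le s\sum_a|\rho_x(a)|\le Cs\sqrt{n\lambda}$ for every $x$. The sum $\sum_x|\alpha_x(h)|$ does not depend on $h$, so it obeys the same bound. Thus for every edge $hh'$,
\begin{equation}\label{alpha}
\Bigl(\sum_x|\alpha_x(h')-\alpha_x(h)|\Bigr)^2\le Cs^2n\lambda\le Cn^{9/5}\lambda .
\end{equation}

\noindent{\bf The part $\beta_x$.}
Define a seminorm by $\|v\|_-^2=\langle v,(I-Q)^{-1}v\rangle$, where the inverse is taken to be zero on constants. By \eqref{poisson},
\[
\cQ(\beta_x)=2\|(I-Q)\beta_x\|_-^2=2\|\lambda\psi_x\one_{V-x}+\tilde Q^s\rho_x\|_-^2 .
\]
For the first term, $\|\lambda\psi_x\one_{V-x}\|_-^2\le\lambda^2(n-1)/\gamma\le\lambda$. For the second, let $\theta=\tilde Q^{2s}(x,x)-1/n$. The lazy walk on any finite connected regular graph satisfies $\theta\le C/\sqrt s$ with a universal constant; see \cite{LO}. By transitivity, $\theta=\frac1n\sum_\mu(1-\mu/2)^{2s}$, where $\mu$ runs over the nonzero eigenvalues of $I-Q$. Averaging over $x$ and expanding in eigenfunctions in the same way, we find
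\[
\|\tilde Q^s\one_x\|_-^2=\frac1n\sum_\mu\frac{(1-\mu/2)^{2s}}{\mu}\le\frac\theta\gamma,\qquad\frac1d\sum_{a\sim x}\|\tilde Q^s(\one_a-\one_x)\|_-^2=2\theta .
\]
Now $\rho_x=q_x\one_x+\sum_{a\sim x}\rho_x(a)(\one_a-\one_x)$. So by \eqref{charge} and the Cauchy--Schwarz inequality,
\[
\|\tilde Q^s\rho_x\|_-\le|q_x|\sqrt{\theta/\gamma}+\Bigl(2d\theta\sum_a|\rho_x(a)|^2\Bigr)^{1/2}\le C\sqrt{n\lambda\theta}.
\]
It follows that $\cQ(\beta_x)\le Cn^{4/5}\lambda$, and hence
\[
\E_{h\sim h'}\Bigl(\sum_x|\beta_x(h')-\beta_x(h)|\Bigr)^2\le\sum_x\cQ(\beta_x)\le Cn^{9/5}\lambda .
\]
Together with \eqref{alpha}, this proves \eqref{goal}. \qed

\section{Appendix A: Eigenvalue bounds for random 3-cycles}

The following estimates are standard, and we include a proof for completeness. The notation is that of Corollary \ref{upper}.

\begin{lemma}\label{chars}
For $m\ge3$, every partition $\nu$ of $m$ satisfies $1-r_\nu\ge c\,k(\nu)/m$. Moreover, $\sum_{k(\nu)=k}d_\nu^2\le2m^{2k}$.
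\end{lemma}
\begin{proof}
Transposing $\nu$ changes neither $r_\nu$ nor $d_\nu$, so assume that $\nu_1\ge\nu_1'$ and write $\nu_1=m-k$. Every representation with $\nu_1=m-k$ occurs in the action of $S_m$ on $k$-tuples of distinct points. So their dimensions add up to at most $m^k$, which gives the second statement.

The content of the box in row $i$ and column $j$ of $\nu$ is $j-i$. Frobenius' formula for a $3$-cycle (see \cite{I}) can be written as
\[
\frac{m(m-1)(m-2)}3\,(1-r_\nu)=\sum_{j=0}^{m-1}j^2-\sum_{\text{boxes}}(\text{content})^2 .
\]
List the boxes row by row. The first row has contents $0,\dots,m-k-1$, and the $i$th of the remaining boxes has content at most $i$ in absolute value. So the right side is at least $\sum_{i=1}^k((m-k-1+i)^2-i^2)\ge k(m-k-1)^2$. This suffices if $k\le m/2$. If $k>m/2$, the $(j+1)$st box of the whole list has content at most $\min(j,m/2)$ in absolute value, and the right side is at least $cm^3$.
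\end{proof}

\section{Appendix B}

To control the parity of the configuration, we need to know that $G$ cannot be very nearly bipartite without being so. Bounds of this kind for Cayley graphs go back to \cite{BGGT}.

\begin{lemma}\label{bottom}
Every eigenvalue $\mu\ne-1$ of $Q$ satisfies $1+\mu\ge\min(\gamma/4,\,2/d)\ge\gamma/n$.
\end{lemma}
\begin{proof}
Let $p$ be the multiplicity of $\mu$. Take an orthonormal basis of the eigenspace as the coordinates of a function $\Psi:V\to\R^p$. By transitivity we can scale it so that $|\Psi(x)|=1$ for all $x$. Then $\E_{x\sim y}\langle\Psi(x),\Psi(y)\rangle=\mu$ and $\E_{x,y}\langle\Psi(x),\Psi(y)\rangle^2=1/p$.

Suppose that $p\ge2$. We have
\[
\|\Psi(x)\Psi(x)^\top-\Psi(y)\Psi(y)^\top\|^2=2-2\langle\Psi(x),\Psi(y)\rangle^2\le4\bigl(1+\langle\Psi(x),\Psi(y)\rangle\bigr).
\]
Applying \eqref{poincare} to each matrix entry gives $1\le2-2/p\le4(1+\mu)/\gamma$.

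If $p=1$, then $\Psi$ takes the values $\pm1$, and $1+\mu$ is twice the proportion of edges whose ends have the same value. These edges form a nonempty $\Gamma$-invariant set. So every vertex lies on one of them, and their proportion is at least $1/d$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{A} G.~Alon. Spectral comparison on Specht modules and mixing of the interchange process. arXiv:2610.22151.

\bibitem{AY} H.~Araki and S.~Yamagami. An inequality for Hilbert--Schmidt norm. \emph{Comm. Math. Phys.} 81 (1981), 89--96.

\bibitem{BSS} J.~Batson, D.~A.~Spielman and N.~Srivastava. Twice-Ramanujan sparsifiers. \emph{SIAM J. Comput.} 41 (2012), 1704--1721.

\bibitem{BGGT} E.~Breuillard, B.~Green, R.~Guralnick and T.~Tao. Expansion in finite simple groups of Lie type. \emph{J. Eur. Math. Soc.} 17 (2015), 1367--1434.

\bibitem{CS} G.-Y.~Chen and L.~Saloff-Coste. The cutoff phenomenon for ergodic Markov processes. \emph{Electron. J. Probab.} 13 (2008), 26--78.

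\bibitem{CH} Y.~Chu and R.~Hough. Solution of the 15 puzzle problem. arXiv:1908.07106.

\bibitem{D} P.~Diaconis. \emph{Group Representations in Probability and Statistics}. Institute of Mathematical Statistics, 1988.

\bibitem{DS} P.~Diaconis and L.~Saloff-Coste. Comparison techniques for random walk on finite groups. \emph{Ann. Probab.} 21 (1993), 2131--2156.

\bibitem{FOW} L.~Flatto, A.~M.~Odlyzko and D.~B.~Wales. Random shuffles and group representations. \emph{Ann. Probab.} 13 (1985), 154--178.

\bibitem{HKS} J.~Hermon, G.~Kozma and J.~Salez. Universality of cutoff for the exclusion process. arXiv:2609.31187.

\bibitem{H} B.~Hough. Cutoff for the sliding puzzle with one blank: the torus, the square board, and higher dimensions. arXiv:2612.35417.

\bibitem{I} R.~E.~Ingram. Some characters of the symmetric group. \emph{Proc. Amer. Math. Soc.} 1 (1950), 358--369.

\bibitem{LO} R.~Lyons and S.~Oveis Gharan. Sharp bounds on random walk eigenvalues via spectral embedding. \emph{Int. Math. Res. Not.} (2018), no.~24, 7555--7605.

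\bibitem{MR} B.~Morris and A.~Raymer. The mixing time of the fifteen puzzle. arXiv:1307.7137. Journal version: \emph{Electron. J. Probab.} 22 (2017), 1--29.

\bibitem{SRS} A.~Schild, S.~Rao and N.~Srivastava. Localization of electrical flows. \emph{Proc. 29th ACM--SIAM Symposium on Discrete Algorithms} (2018), 1577--1584.

\bibitem{U} A.~Uhlmann. The ``transition probability'' in the state space of a $*$-algebra. \emph{Rep. Math. Phys.} 9 (1976), 273--279.

\bibitem{DW} D.~B.~Wilson. Mixing times of lozenge tiling and card shuffling Markov chains. \emph{Ann. Appl. Probab.} 14 (2004), 274--325.

\bibitem{RW} R.~M.~Wilson. Graph puzzles, homotopy, and the alternating group. \emph{J. Combin. Theory Ser. B} 16 (1974), 86--96.

\end{thebibliography}
\end{document}
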